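\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{examples}[proposition]{Examples}
\numberwithin{equation}{section}
\newcommand{\ot}{\otimes}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\md}{\mbox{-}\mathrm{mod}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\BrPic}{BrPic}
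\DeclareMathOperator{\Circ}{Circ}
\DeclareMathOperator{\FPdim}{FPdim}

\begin{document}
\title[Classification of spin chains]{Classification of spin chains for quasi-Hopf algebras and finite tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Iterating two-sided crossed products turns a finite dimensional quasi-Hopf algebra into a spin chain. We classify these chains and their isomorphisms, without assuming semisimplicity or positivity. Two chains are isomorphic exactly when the quantum doubles have braided equivalent module categories. Modulo finite depth circuits, an automorphism is determined by a braided autoequivalence of this category and a numerical index, and we find all the pairs that occur. Both facts come from a structure theorem for the spin chains of arbitrary finite tensor categories: every isomorphism of bounded spread is a generalized translation in a Morita context. We also prove that every translation invariant net which is factorial, Haag dual and of finite index comes from a finite tensor category.
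\end{abstract}
\maketitle

\section{Introduction}

A spin chain assigns a finite dimensional algebra to each finite interval of $\Z$, so that the algebras of disjoint intervals commute. Nill and Szlach\'anyi \cite{ns} built such a chain from a finite dimensional $C^*$-Hopf algebra $H$ and found that its superselection sectors are governed by the quantum double $D(H)$. Hausser and Nill \cite{hn} extended the construction to quasi-Hopf algebras by iterating two-sided crossed products. Bulacu, Panaite and Van Oystaeyen \cite{bpv} made the iteration explicit by means of two-sided generalized smash products. We denote the resulting chain by $\A(H)$.

These papers lead from an algebra to a chain. Here we go in the opposite direction, and ask which chains arise from this kind of algebraic data, when two of them are isomorphic, and what their automorphisms are. Isomorphisms are required to move supports by a bounded distance. Automorphisms of this kind are also called quantum cellular automata, and they are counted modulo finite depth circuits.

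For a chain of full matrix algebras, automorphisms are classified by the index of Gross, Nesme, Vogts and Werner \cite{gnvw}. For the chain of a unitary fusion category, Jones \cite{j} showed that an isomorphism induces a braided equivalence of Drinfeld centers. Jones and Lim \cite{jl} added an index, introduced generalized translations, and proved that the index is complete for the Fibonacci chain. Further results concern the extension of dualities \cite{jsw}, abelian symmetry groups \cite{mlc}, and isomorphism after adding infinite dimensional ancillas \cite{bj}. For abstract $C^*$-chains, the sectors are described as a Drinfeld center in \cite{hjjy}, under suitable hypotheses. All this work uses positivity, and so concerns semisimple categories.

We treat all finite tensor categories, over an algebraically closed field of any characteristic, and we use no ancillas. For quasi-Hopf algebras the answer is as follows. \emph{The chains $\A(H)$ and $\A(K)$ are isomorphic if and only if $D(H)\md$ and $D(K)\md$ are braided equivalent, and there is a central extension}
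\[
1\longrightarrow \Z^{\omega}\longrightarrow \Aut\A(H)/\Circ\A(H)\longrightarrow \Aut^{\rm br}(D(H)\md)\longrightarrow 1,
\]
\emph{where $\omega$ is the number of primes dividing $\dim H$.}

The paper is arranged as follows. Section \ref{s2} fixes the terminology. In Section \ref{s3} we identify the iterated two-sided crossed products with endomorphism algebras of tensor powers of the regular module. In Section \ref{s4} we recover the tensor category from the bimodules over the algebra of a half-line.

In Section \ref{s5} we characterize the translation invariant chains of this type by three axioms. The axioms mention no category, coproduct or antipode.

In Section \ref{s6} we prove the structure theorem for the chain of a finite tensor category: every isomorphism is a generalized translation. In Section \ref{s7} we deduce a complete invariant of isomorphisms modulo circuits. This includes all unitary fusion chains, for which the circuits can be taken unitary. In Section \ref{s8} we apply these results to quasi-Hopf algebras.

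A word about methods. Recovering a tensor category from a tower of algebras is the basic idea of subfactor theory, see \cite{ek}. There it rests on conditional expectations and orthogonal complements, which are not available to us. We replace them by a direct description of all sub-bimodules (Proposition \ref{half}), and by the theorem of Coulembier, Stroi\'nski and Zorman \cite{csz} that simple algebras are exact. Our description of sub-bimodules is close in spirit to their description of stable ideals. The model for Theorem \ref{structure} is the block decomposition of Schumacher and Werner \cite{sw}, and Corollary \ref{shift} is a categorical form of Williams' shift equivalence \cite{w}.

\section{Preliminaries}\label{s2}

The field $k$ is algebraically closed. For tensor categories we follow \cite{egno}, and we suppress associativity constraints. The duals of $z$ come with evaluations $z^*\ot z\to\one$ and $z\ot{}^*z\to\one$.

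For an object $G$ of an abelian category, $\langle G\rangle$ denotes the full subcategory of subquotients of finite direct sums of copies of $G$. Suppose that $G$ has finite length $\ell$ and that the Hom spaces of $\langle G\rangle$ are finite dimensional. Then $\langle G\rangle$ is the category of finite dimensional modules over a finite dimensional algebra \cite[2.14]{del}. If this algebra is chosen basic, $G$ is a faithful module of dimension $\ell$, so the algebra has dimension at most $\ell^2$.

\subsection{Morita contexts}
A \emph{Morita context} indexed by a set $J$ is a $k$-linear $2$-category $\M$ with set of objects $J$, whose Hom categories $\M_{jl}$ are nonzero finite abelian categories, whose units are simple, and whose $1$-morphisms have both duals. Composition is written $\ot:\M_{jl}\times\M_{lm}\to\M_{jm}$. For finite $J$ this is the same as an indecomposable finite multitensor category. We use the following facts, see \cite{egno,eo,dn}.
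\begin{itemize}
\item[(M1)] The product is exact in each variable, and a product of nonzero objects is nonzero. Projective objects are injective. A product with a projective factor is projective. The product of a projective generator and a nonzero object, in either order, is a projective generator.
\item[(M2)] Each $\M_{jj}$ is a finite tensor category, each $\M_{jl}$ is an invertible bimodule category, and $\M_{jl}\boxtimes_{\M_{ll}}\M_{lm}\simeq\M_{jm}$.
\item[(M3)] The function $d(z)=\FPdim(z\ot z^*)^{1/2}$ is additive on exact sequences, multiplicative, and invariant under duality. It is at least $1$ on nonzero objects and equals $\FPdim$ on $\M_{jj}$.
\end{itemize}
We also need the main theorem of \cite{csz}: a simple algebra in a finite tensor category is exact. Consequently:
\begin{itemize}
\item[(M4)] The bimodules over a family of simple algebras in a finite tensor category form a Morita context.
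\end{itemize}

A context \emph{between} finite tensor categories $\C$ and $\D$ is one indexed by $\{0,1\}$, with chosen tensor equivalences $\C\simeq\M_{00}$ and $\D\simeq\M_{11}$. Equivalences of such contexts must respect these choices up to tensor isomorphism. Their classes correspond to the classes of invertible $\C$-$\D$-bimodule categories, and for $\C=\D$ they form the group $\BrPic(\C)$. A context between $\C$ and $\D$ exists if and only if the centers $Z(\C)$ and $Z(\D)$ are braided equivalent \cite[\S8.12]{egno}. Moreover $\BrPic(\C)\cong\Aut^{\rm br}(Z(\C))$ \cite{dn}.

\subsection{Nets, strings and chains}
A \emph{net} is an algebra $A$ which is the union of finite dimensional unital subalgebras $A_I$, indexed by the finite intervals of $\Z$. We require that $A_I\subseteq A_J$ for $I\subseteq J$, and that $A_I$ and $A_J$ commute for disjoint $I,J$. We put
\[
L_j=L_j^A=\bigcup_{h<j}A_{(h,j]}.
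\]

A \emph{string} in a Morita context indexed by $\Z$ is a sequence $x_j\in\M_{j,j+1}$ such that, for some $r$, all the products $x_{j,j+r}$ are projective generators. Here $x_{j,l}=x_j\ot\cdots\ot x_{l-1}$. Its \emph{chain} is the net
\[
A_{(j,l]}=\End(x_{j,l}),
\]
with inclusions $f\mapsto 1\ot f\ot 1$.

If $X$ is a projective generator of a finite tensor category $\C$, we may take $\M_{jl}=\C$ and $x_j=X$. This gives the chain $A(\C,X)$, with local algebras $\End(X^{\ot n})$. The case where only some tensor power of $X$ is a projective generator reduces to this one by grouping sites.

\subsection{Isomorphisms and circuits}
An \emph{isomorphism} of nets is an algebra isomorphism $\alpha:A\to B$ such that, for some $s$, both $\alpha$ and $\alpha^{-1}$ map the algebra of each interval $(j,l]$ into that of $(j-s,l+s]$. We then say that $\alpha$ has \emph{spread} at most $s$.

Take a partition of $\Z$ into intervals $I$ of bounded length, and invertible elements $u_I\in A_I$, called gates. The automorphism $\prod_I\Ad u_I$ is a \emph{layer}. Finite products of layers are \emph{circuits}, and they form a group $\Circ A$. An isomorphism transforms a layer into a product of commuting gates with supports of bounded length, and these can be distributed among finitely many layers. Hence isomorphisms transform circuits into circuits.

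\section{Iterated two-sided crossed products as endomorphism algebras}\label{s3}

Let $H$ be a finite dimensional quasi-Hopf algebra. The algebra $\A(H)_I$ is the iterated two-sided crossed product $H\rtimes H^*\ltimes H\rtimes\cdots\ltimes H$, with one copy of $H$ for each site of $I$ \cite[\S8]{bpv}. The inclusions are given by inserting units.

\begin{proposition}\label{ident}
There is an anti-isomorphism $\A(H)\to A(H\md,H)$ which preserves the algebra of each interval.
\end{proposition}

\begin{proof}
For $V,W\in H\md$ put $T(V,W)=V\ot H\ot W^\vee$, where $W^\vee$ is the linear dual, a right $H$-module. Let $p,q,t$ be three copies of the inverse reassociator $\Phi^{-1}$. Define a product $T(V,W)\times T(V',W')\to T(V\ot V',W\ot W')$ by
\begin{multline}\label{site}
(v\ot h\ot w)(v'\ot h'\ot w')\\
=(p^1v\ot p^2h_1q^1v')\ot p^3h_2q^2h'_1t^1\ot(wq^3h'_2t^2\ot w't^3).
\end{multline}
This is the formula for the two-sided smash product in \cite[\S5]{bpv}. Matrix coefficients identify the bimodule $H^*$ with the coend $\int^WW^\vee\ot W$, and convolution corresponds to the tensor product of modules. By induction on $n$, the coactions listed in \cite[\S8]{bpv} therefore give
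\[
\A(H)_{(0,n]}=\int^{W_1,\dots,W_{n-1}}T(k,W_1)\ot T(W_1,W_2)\ot\cdots\ot T(W_{n-1},k),
\]
with the product (\ref{site}) at each site.

The space $T(V,W)$ is a bimodule over $T(k,k)=H$. For $Z\in H\md$ we have $T(V,W)\ot_HZ=V\ot E_W(Z)$, where $E_W=(H\ot W^\vee)\ot_H-$. The functor $E_W$ is left adjoint to $-\ot W$, so $E_W\cong-\ot{}^*W$. Formula (\ref{site}) is the composite of three maps:
\begin{itemize}
\item[-] $E_W(V'\ot Z)\to V'\ot E_W(Z)$, given by $q$;
\item[-] $V\ot(V'\ot Z)\to(V\ot V')\ot Z$, given by $p$;
\item[-] $E_WE_{W'}\to E_{W\ot W'}$, given by $t$.
\end{itemize}
The second is an associativity constraint, and the other two are the mates of associativity constraints under the adjunction. Hence
\[
T(V,W)\cong\Hom_H(H,V\ot H\ot{}^*W),
\]
and the product of $f$ and $f'$ becomes $(1_V\ot f'\ot1_{{}^*W})\circ f$.

Let $\sigma={}^{**}(-)$, a tensor autoequivalence. Given morphisms $f_i:H\to W_{i-1}\ot H\ot{}^*W_i$, form the tensor product of the $\sigma^i(f_i)$. Then contract each adjacent pair $\sigma^i({}^*W_i\ot{}^{**}W_i)$ by the evaluation. This defines an anti-homomorphism
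\[
\A(H)_{(0,n]}\to\End_H(\sigma H\ot\cdots\ot\sigma^nH),
\]
compatible with the inclusions of intervals. It is bijective by induction on $n$, because contraction gives an isomorphism
\[
\int^W\Hom(U,U'\ot{}^*W)\ot\Hom(Z,{}^{**}W\ot Z')\cong\Hom(U\ot Z,U'\ot Z').
\]
This last statement is the Yoneda lemma, as $\Hom(U,U'\ot{}^*W)=\Hom(U'^*\ot U,{}^*W)$. Finally $\sigma^iH\cong H$, since $\sigma$ twists modules by an automorphism of $H$.
\end{proof}

Passing to opposite algebras changes neither isomorphisms nor circuits. So we may work with $A(H\md,H)$ in place of $\A(H)$.

\section{Bimodules over half-line algebras}\label{s4}

Let $A$ be the chain of a string $(x_j)$ in $\M$. For $z\in\M_{jl}$ define an $L_j$-$L_l$-bimodule
\[
F_{jl}(z)=\varinjlim_{n\to-\infty}\Hom(x_{n,l},\,x_{n,j}\ot z).
\]
The transition maps $f\mapsto1\ot f$ are injective, and both actions are by composition.

Let $N,N'$ be subalgebras of $A$, each contained in some $L_m$. An $N$-$N'$-bimodule is \emph{tame} if it is a subquotient of a finite direct sum of copies of $L_m$, for some large $m$. Tame bimodules form a category $\T(N,N')$.

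\begin{proposition}\label{half}
{\rm(i)} The functors $F_{jl}$ are exact and faithful, and $F_{jj}(\one)=L_j$. There are natural associative isomorphisms $F_{jl}(z)\ot_{L_l}F_{lm}(z')\cong F_{jm}(z\ot z')$.

{\rm(ii)} Every sub-bimodule of $F_{jl}(z)$ is of the form $F_{jl}(z')$, with $z'\subseteq z$.

{\rm(iii)} $F_{jl}$ is an equivalence $\M_{jl}\to\T(L_j,L_l)$.

{\rm(iv)} $L_j$ is simple. For $j<l$ we have $F_{jl}(x_{j,l})=L_l$, and $f\in A_{(j,l]}$ acts on it by left multiplication. The centralizer of $L_j$ in $L_l$ is $A_{(j,l]}$.
\end{proposition}

\begin{proof}
(i) For $n\ll0$ the object $x_{n,l}$ is a projective generator. With (M1), this gives exactness and faithfulness. Consider the map
\[
\Hom(x_{n,l},U)\ot_{\End(x_{n,l})}\Hom(x_{n,m},x_{n,l}\ot z')\to\Hom(x_{n,m},U\ot z')
\]
sending $f\ot g$ to $(f\ot1)g$. It is bijective for $U=x_{n,l}$, and both sides are right exact in $U$. So it is always bijective. Take $U=x_{n,j}\ot z$ and pass to the limit.

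(ii) Let $S$ be a sub-bimodule. Each $f:x_{n,l}\to x_{n,j}\ot z$ has a mate $f^\flat:x_{n,j}^*\ot x_{n,l}\to z$, whose image is unchanged by the transition maps. Let $z'$ be the sum of these images for all $f\in S$. Then $S\subseteq F_{jl}(z')$. As $z$ has finite length, $z'$ is the sum of the images of the mates of finitely many $f_t\in S$, which we may take at the same level $n$.

Let $g:x_{h,l}\to x_{h,j}\ot z'$, with $h\le n-r$. Since $x_{h,l}$ is projective, we can write $g=\sum_t(1\ot f_t^\flat)g_t$. Put $Q=x_{h,j}\ot x_{n,j}^*$. Then
\[
1_{x_{h,j}}\ot f_t^\flat=(e\ot1_z)(1_Q\ot f_t),
\]
where $e:Q\ot x_{n,j}\to x_{h,j}$ is given by the evaluation. The object $Q$ is projective, so $1_Q$ is a sum of maps factoring through the generator $x_{h,n}$. It follows that $g$ is a sum of terms
\[
(u\ot1_z)(1_{x_{h,n}}\ot f_t)v,\qquad u\in\End(x_{h,j}),\quad v\in\End(x_{h,l}).
\]
These terms lie in $S$. Hence $S=F_{jl}(z')$.

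(iii) The graph of a bimodule map $F_{jl}(z)\to F_{jl}(z')$ is $F_{jl}(G)$ for some $G\subseteq z\oplus z'$. The projection $G\to z$ is invertible, because $F_{jl}$ is exact and faithful. So $F_{jl}$ is full. By (i) and (ii), its essential image is closed under subquotients. For large $m$ we have $L_m=F_{jl}(x_{j,m}\ot x_{l,m}^*)$, and $x_{j,m}\ot x_{l,m}^*$ is a generator. Thus the essential image is $\T(L_j,L_l)$.

(iv) Simplicity is (ii) for $z=\one$. The second sentence is clear from the definition of $F_{jl}$. The endomorphisms of the $L_j$-$L_l$-bimodule $L_l$ are the left multiplications by elements of the centralizer, so the last assertion follows from (iii).
\end{proof}

A \emph{half-line algebra} is a simple subalgebra $N$ with $L_h\subseteq N\subseteq L_m$ for some $h,m$.

\begin{proposition}\label{context}
The categories $\T(N,N')$, with the tensor product of bimodules, form a Morita context indexed by the half-line algebras.
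\end{proposition}

\begin{proof}
It suffices to treat finitely many half-line algebras, all lying between $L_h$ and $L_m$. By Proposition \ref{half}, they are simple algebras in the finite tensor category $\T(L_h,L_h)\simeq\M_{hh}$. In view of (M4), we only have to show that an $N$-$N'$-bimodule $Z$ is tame if and only if it is tame as an $L_h$-bimodule.

One implication is clear. Suppose that $Z$ is tame over $L_h$. The bimodule $Z$ is a quotient of $N\ot_{L_h}Z\ot_{L_h}N'$. This embeds in $L_m\ot_{L_h}Z\ot_{L_h}L_m$, since the product in $\T(L_h,L_h)$ is exact. The last bimodule belongs to $\T(L_m,L_m)$, by Proposition \ref{half}(i) and (iii). So $Z\in\T(N,N')$.
\end{proof}

An isomorphism between the chains of two strings preserves half-line algebras and tame bimodules. Therefore the Morita class of $\M_{00}$, and with it the center $Z(\M_{00})$, is an invariant of the chain.

\section{An axiomatic description of chains}\label{s5}

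A net $A$ is \emph{translation invariant} if it has an automorphism $\tau$ with $\tau(A_I)=A_{I+1}$ for all $I$. Consider the following axioms for such a net.
\begin{itemize}
\item[(A1)] \emph{Factoriality.} The algebra $L_0$ is simple and von Neumann regular.
\item[(A2)] \emph{Haag duality.} For $l>0$, the centralizer of $L_0$ in $L_l$ is $A_{(0,l]}$.
\item[(A3)] \emph{Finite index.} $L_1$ is projective as a left and as a right $L_0$-module. There is $r\geq1$ such that $A_{I\cup J}=A_IA_J$ whenever $I$ and $J$ share at least $r$ sites.
\end{itemize}
Regularity is automatic when the local algebras are semisimple.

\begin{theorem}\label{axioms}
A translation invariant net is the chain of a string if and only if it satisfies {\rm(A1)--(A3)}.

In that case the string can be chosen in a context $\B$ for which $\tau$ identifies all the $\B_{jj}$ with one finite tensor category $\C$. If $\B_{01}$ has finite order in $\BrPic(\C)$, the net becomes $A(\C,X)$, for some $X$, after grouping sites.
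\end{theorem}

The last hypothesis always holds for fusion categories in characteristic zero, whose Brauer--Picard groups are finite \cite{eno}.

\begin{proof}
Suppose first that $A$ is the chain of a string. Simplicity and (A2) are in Proposition \ref{half}. For $f\in\End(x_{n,0})$, the image of $1_{x_{n-r,n}}\ot f$ is projective and injective, so $f$ is regular in $L_0$. The bimodule $L_1=F_{00}(x_0\ot x_0^*)$ has both duals, so it is projective on both sides.

Next let $U,Z,V$ be three consecutive products of the $x_j$, with $Z$ a projective generator. Duality gives
\[
\End(U\ot Z\ot V)\cong\Hom(Z\ot V\ot{}^*V,\;{}^*U\ot U\ot Z).
\]
The products $(g\ot1_V)(1_U\ot f)$ correspond to the maps which factor through $Z$. These span, because $Z\ot V\ot{}^*V$ is projective. Products in the other order are treated symmetrically. This proves (A3).

Now assume (A1)--(A3). By translation they hold at every site, and (A3) gives
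\begin{equation}\label{prod}
L_l=L_hA_{(h-r,l]}=A_{(h-r,l]}L_h\qquad(h\le l).
\end{equation}
Thus $L_l$ is finitely generated projective over $L_h$ on both sides.

Let $y\ne0$ be a finitely generated projective $L_j$-module. Then $\End(y^m)$ is a union of finite dimensional algebras, so one-sided inverses in it are two-sided. Consequently
\begin{equation}\label{finite}
\mbox{$y^t$ is a direct summand of $y^m$ only if $t\le m$.}
\end{equation}
We also recall that, over a regular ring, finitely generated submodules of projective modules are direct summands.

Call an $L_j$-$L_l$-bimodule \emph{local} if it is finitely generated projective on both sides and each of its elements commutes with some $L_h$. Let $\B_{jl}$ be the category of local bimodules. Locality is preserved by tensor products and by restriction to smaller half-lines. Put $x_j=L_{j+1}\in\B_{j,j+1}$. Then $x_{j,l}=L_l$, and (A2) gives $\End(x_{j,l})=A_{(j,l]}$, compatibly with the inclusions. It remains to show that $\B$ is a Morita context and that $(x_j)$ is a string.

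\emph{Step 1: $\B_{jl}$ is abelian, with objects of finite length.} Let $z\in\B_{jl}$, and let $z_0\subseteq z$ be a finite dimensional subspace. It commutes with some $L_h$, so by (\ref{prod})
\[
L_jz_0L_l=L_jz_0A_{(h-r,l]}=A_{(h-r,j]}z_0L_l.
\]
Hence a finitely generated sub-bimodule is finitely generated on each side. It is then a direct summand on each side, so it is local, and so is the quotient.

Suppose that $z$ has $m$ generators on each side, and take a strictly increasing chain of such sub-bimodules with $t$ successive quotients. Each quotient $w$ has $m$ generators as a right module. Its left annihilator is zero, since $L_j$ is simple. So $L_j$ embeds in the left module $w^m$, necessarily as a summand. Therefore $L_j^t$ is a summand of $z^m$, and hence of $L_j^{m^2}$. By (\ref{finite}), $t\le m^2$. Thus $z$ has finite length and all its subquotients are local.

The endomorphism ring of a simple object is a division algebra algebraic over $k$, hence is $k$. So Hom spaces are finite dimensional. Tensor products are exact. A nonzero local bimodule is a generator on each side, so products of nonzero objects are nonzero. The units are simple by (A1).

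\emph{Step 2: duals.} Let $z\in\B_{jl}$ have right generators $v_1,\dots,v_m$ commuting with $L_h$. Evaluation at the $v_i$ embeds $z^*=\Hom_{-L_l}(z,L_l)$ in $L_l^m$ as an $L_l$-$L_h$-bimodule. So $z^*\in\B_{lh}$, by Step 1. As an $L_l$-$L_j$-bimodule, $z^*$ is a quotient of the local bimodule $z^*\ot_{L_h}L_j$, so it is local. The other dual is treated symmetrically.

\emph{Step 3: $\B_{00}$ is finite.} For $h\le-r$ put $Y_h=x_{h,0}$. If $z\in\B_{00}$ has $m$ right generators commuting with $L_h$, they define an epimorphism
\begin{equation}\label{epi}
Y_h^m\to Y_h\ot z.
\end{equation}
So $z$ is a quotient of $(Y_h^*\ot Y_h)^m$. Hence $\B_{00}$ is the increasing union of the categories $\langle Y_h^*\ot Y_h\rangle$. We bound their size independently of $h$.

Let $G=L_{h+r}\in\B_{hh}$. Up to translation, $G$ does not depend on $h$. By (A3) we have $L_0=A_{(h,0]}L_{h+r}$, and left multiplications by elements of $A_{(h,0]}$ are $L_h$-bimodule maps. Therefore $Y_h\ot Y_h^*=L_0$ belongs to $\langle G\rangle$.

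Choose a simple subobject $y$ of $Y_h$. Then $Y_h\ot y^*$ and $y\ot y^*$ belong to $\langle G\rangle$. Let $G$ have $m$ right generators. Every simple object $c$ of $\langle G\rangle$ is a composition factor of $G$, so it also has $m$ right generators. Thus $c\ot y$ is a quotient of $y^m$ as a right module, and (\ref{finite}) gives
\[
\dim\Hom(c,y\ot y^*)=\dim\Hom(c\ot y,y)\le m.
\]
It follows that $y\ot y^*$ embeds in $E$, the sum of $m$ copies of a fixed injective cogenerator of $\langle G\rangle$.

Since $Y_h$ is a quotient of $Y_h\ot y^*\ot y$, we have $Y_h\in\langle G\ot y\rangle$. Hence $Y_h^*\ot Y_h\in\langle W\rangle$, where $W=y^*\ot G^*\ot G\ot y$. Tensoring with a nonzero object does not decrease length, so
\[
\operatorname{length}W\le\operatorname{length}(y\ot W\ot y^*)\le\operatorname{length}(E\ot G^*\ot G\ot E)=:\ell,
\]
and $\ell$ is independent of $h$. The basic algebra of $\langle Y_h^*\ot Y_h\rangle$ therefore has dimension at most $\ell^2$. A proper inclusion between these categories strictly increases this dimension. So their union is one of them, and $\C=\B_{00}$ is a finite tensor category.

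By translation, all $\B_{jj}$ are finite. If $P$ is a projective generator of $\B_{jj}$ and $0\ne x\in\B_{jl}$, then $P\ot x$ is a projective generator of $\B_{jl}$. So $\B$ is a Morita context.

\emph{Step 4: $(x_j)$ is a string.} Take an epimorphism $P\to\one=L_0$, with $P$ a projective generator of $\C$. For $h\ll0$ there is a preimage of $1$ commuting with $L_h$. It splits the map $Y_h\ot P\to Y_h$, so $Y_h$ is projective. By (\ref{epi}) with $z=P$, it is also a generator for $h\ll0$. Now use translation invariance.

Finally, $\B_{0m}$ is the $m$-th power of $\B_{01}$ in $\BrPic(\C)$. Suppose it is trivial, with $m$ large. Then there is an invertible $w\in\B_{0m}$ such that $V\ot w\cong w\ot\tau^mV$ for all $V\in\C$. Put $X=x_{0,m}\ot w^{-1}$. Choose invertible objects $w_j\in\B_{0,jm}$ with $w_0=\one$ and $w_{j+1}\cong w_j\ot\tau^{jm}w$. Then
\[
w_j\ot x_{jm,(j+1)m}\ot w_{j+1}^{-1}\cong w_j\ot\tau^{jm}X\ot w_j^{-1}\cong X.
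\]
So the net obtained by grouping $m$ sites is $A(\C,X)$.
\end{proof}

\section{Isomorphisms vs Morita contexts}\label{s6}

In the rest of the paper we consider only chains of the form $A=A(\C,X)$ and $B=A(\D,Y)$. We write $X^n$ for $X^{\ot n}$ and $X^{\oplus n}$ for direct sums.

\begin{definition}
Let $\M$ be a context between $\C$ and $\D$. A \emph{factorization of width $s$} consists of objects $a_i\in\M_{01}$, $b_i\in\M_{10}$ and isomorphisms
\[
\xi_i:X^{2s}\to a_i\ot b_i,\qquad\eta_i:Y^{2s}\to b_{i-1}\ot a_i\qquad(i\in\Z).
\]
Attach $\xi_i$ to the sites $(2is,2is+2s]$ of $A$, and $\eta_i$ to the sites $(2is-s,2is+s]$ of $B$. Both algebras are then identified with the chain of the string $x_{2i}=a_i$, $x_{2i+1}=b_i$, with indices of $\M$ read modulo $2$. The resulting isomorphism $A\to B$ is the \emph{generalized translation} defined by the factorization.
\end{definition}

If $m$ is odd, grouping $m$ consecutive $x_j$ gives a factorization of width $ms$ defining the same isomorphism.

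Let $\alpha:A\to B$ be any isomorphism, and use it to identify $A$ with $B$. All the $L_i^A$ and $L_i^B$ are then half-line algebras. By Propositions \ref{half} and \ref{context}, the tame bimodules over $L_0^A$ and $L_0^B$ form a context between $\C$ and $\D$. We denote it by $\M(\alpha)$.

For $N=L_i^A$, let $\pi_N$ be the invertible bimodule $F^A_{0i}(\one)$. For $N=L_i^B$, let $\pi_N=F^B_{0i}(\one)$. Given two such algebras $N\subseteq N'$, put
\[
[N,N']=\pi_N\ot_NN'\ot_{N'}\pi_{N'}^{-1}\in\M(\alpha).
\]
There are associative isomorphisms $[N,N']\ot[N',N'']\cong[N,N'']$. By Proposition \ref{half} we have, compatibly with them,
\[
[L_i^A,L_j^A]\cong X^{j-i},\qquad[L_i^B,L_j^B]\cong Y^{j-i}.
\]
Whenever $L_0^A\subseteq L_s^B$, we set
\[
e_s(\alpha)=[L_0^A,L_s^B]\in\M(\alpha)_{01}.
\]
Note that $e_{s+1}(\alpha)\cong e_s(\alpha)\ot Y$.

\begin{theorem}\label{structure}
{\rm(i)} An isomorphism $\alpha:A\to B$ of spread at most $s$ is the generalized translation defined by a factorization of width $s$ in $\M(\alpha)$, with $a_0=e_s(\alpha)$.

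{\rm(ii)} If $\alpha$ is defined by a factorization of width $s$ in a context $\M$, there is an equivalence of contexts $\M\to\M(\alpha)$ taking $a_0$ to $e_s(\alpha)$.
\end{theorem}

\begin{proof}
In both parts put $N_j=L^A_{js}$ for even $j$, and $N_j=L^B_{js}$ for odd $j$. Then $N_j\subseteq N_{j+1}$.

(i) Let $x_j=[N_j,N_{j+1}]$. The isomorphisms $x_j\ot x_{j+1}\cong[N_j,N_{j+2}]$ provide the $\xi_i$ and the $\eta_i$. Let $j<l$ be even and $f\in A_{(js,ls]}$. By Proposition \ref{half}(iv), $f$ acts on $x_{j,l}=[N_j,N_l]$ through left multiplication on $N_l$. As $f$ commutes with $N_j$, the map $1\ot f\ot1$ on $x_{j-1,l+1}$ is given by left multiplication by $f$ on $N_{l+1}$. By the same proposition, applied to $B$, this is the action of $\alpha(f)$. So the factorization defines $\alpha$.

(ii) The $N_j$ are the algebras $L_j$ of the string $(x_j)$. Proposition \ref{half}, applied to this string, gives an equivalence from $\M$ to the context of tame bimodules over $N_0$ and $N_1$. It takes $a_0$ to $N_1$. It restricts to $F^A_{00}$ on $\C$ and to $F^B_{ss}$ on $\D$, as one sees by computing the limits over even and over odd indices respectively. Now conjugate by $\pi_{N_1}$.
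\end{proof}

\begin{corollary}\label{shift}
The chains $A(\C,X)$ and $A(\D,Y)$ are isomorphic if and only if there are a context $\M$ between $\C$ and $\D$, objects $a\in\M_{01}$, $b\in\M_{10}$, and $m\ge1$ such that
\[
a\ot b\cong X^m,\qquad b\ot a\cong Y^m.
\]
In that case there is an isomorphism commuting with a nonzero power of the translation.
\end{corollary}

\begin{proof}
Given $a$ and $b$, the objects $a\ot b\ot a$ and $b$ form a constant factorization of width $m$.

Conversely, take the factorization of Theorem \ref{structure}. After grouping by three, all the $a_i$ are projective. They satisfy $d(a_i)\le d(X)^{2s}$, so they fall into finitely many isomorphism classes. Choose $i<j$ with $a_i\cong a_j$, and put $a=a_i$ and $b=b_i\ot a_{i+1}\ot\cdots\ot b_{j-1}$.
\end{proof}

\section{Classification up to circuits}\label{s7}

\begin{theorem}\label{complete}
For isomorphisms $\alpha,\beta:A\to B$ the following are equivalent.
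\begin{itemize}
\item[(i)] $\alpha^{-1}\beta$ is a circuit.
\item[(ii)] There is an equivalence of contexts $\Psi:\M(\alpha)\to\M(\beta)$ such that
\[
X^r\ot\Psi(e_s(\alpha))\cong X^r\ot e_s(\beta)
\]
for some, and hence for all sufficiently large, $r$ and $s$.
\item[(iii)] $\beta=\gamma'\alpha\gamma$, where $\gamma$ is a layer of $A$ and $\gamma'$ is a layer of $B$.
\end{itemize}
\end{theorem}

\begin{proof}
(iii)$\Rightarrow$(i) holds because isomorphisms transform circuits into circuits.

(i)$\Rightarrow$(ii). Condition (ii) is an equivalence relation, so we may assume that $\beta=\alpha\gamma$ with $\gamma$ a layer. Take a factorization of $\alpha$ whose width $s$ exceeds the spread of $\alpha$ plus the lengths of the gates. Write $\gamma=\gamma_2\gamma_1$, where $\gamma_1$ consists of the gates lying inside the blocks $(2is,2is+2s]$ and $\gamma_2$ consists of the others. The gates of $\alpha\gamma_2\alpha^{-1}$ lie inside the blocks $(2is-s,2is+s]$. Hence $\beta=(\alpha\gamma_2\alpha^{-1})\alpha\gamma_1$ is defined by the same objects $a_i,b_i$, with modified $\xi_i,\eta_i$. Apply Theorem \ref{structure}(ii).

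(ii)$\Rightarrow$(iii). Using Theorem \ref{structure}(i) and $\Psi$, we realize $\alpha$ and $\beta$ by factorizations $(a_i,b_i)$ and $(a'_i,b'_i)$ of the same width $s$, in the same context $\M$. They satisfy $X^r\ot a_0\cong X^r\ot a'_0$.

Let $\Gamma$ be the Grothendieck group of projective objects of $\M_{01}$, which is free of finite rank $t$. Let $\lambda$ and $\mu$ be its commuting endomorphisms $X\ot-$ and $-\ot Y$. Put $g_i=[X\ot a_i]-[X\ot a'_i]\in\Gamma$. Both $X^{2s}\ot a_{i+1}$ and $a_i\ot Y^{2s}$ are isomorphic to $a_i\ot b_i\ot a_{i+1}$, and likewise for the $a'_i$. So
\[
\lambda^{2s}g_{i+1}=\mu^{2s}g_i.
\]
A power of $\lambda\mu$ kills $g_0$, so the same is true for every $g_i$. Since $\Gamma$ has rank $t$, we get $(\lambda\mu)^tg_i=0$ for all $i$. Therefore
\[
X^{t+1}\ot a_i\ot Y^{t+1}\cong X^{t+1}\ot a'_i\ot Y^{t+1}\qquad(i\in\Z).
\]
Choose $q$ with $2sq>t$, and group both factorizations by $4q+1$. The new objects of type $a$ have the form $X^{2sq}\ot a_i\ot Y^{2sq}$. So we may assume that $a_i\cong a'_i$ for all $i$.

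Now group once more, by three. We have
\[
a_i\ot b_i\ot a_{i+1}\cong X^{2s}\ot a_{i+1}\cong a'_i\ot b'_i\ot a'_{i+1}.
\]
Also $a_{i+1}\ot b_{i+1}\cong X^{2s}\cong a_{i+1}\ot b'_{i+1}$, whence
\[
b_i\ot a_{i+1}\ot b_{i+1}\cong b_i\ot a_{i+1}\ot b'_{i+1}\cong Y^{2s}\ot b'_{i+1}\cong b'_i\ot a'_{i+1}\ot b'_{i+1}.
\]
Thus we may assume that the two factorizations have the same objects. Then (iii) holds, with gates $\xi_i^{-1}\xi'_i$ for $\gamma$ and $\eta_i'^{-1}\eta_i$ for $\gamma'$.
\end{proof}

\begin{corollary}
Let $\C$ and $\D$ be unitary fusion categories, and let $\alpha,\beta$ be $*$-isomorphisms. Then condition {\rm(ii)} of Theorem \ref{complete} holds if and only if $\alpha^{-1}\beta$ is a product of two layers with unitary gates.
\end{corollary}

\begin{proof}
Assume (ii). Theorem \ref{complete}, applied to the identity and $\alpha^{-1}\beta$, gives $\alpha^{-1}\beta=\Ad v\,\Ad u$, where $u$ and $v$ denote two layers of gates. This map preserves $*$, so $\Ad (v^*v)^{-1}=\Ad(uu^*)$. Both sides are locally finite diagonalizable operators on $A$ with positive eigenvalues. Such an operator has a unique square root of the same kind. Hence $\Ad|v|^{-1}=\Ad|u^*|$. Write each gate in polar form, $v=v'|v|$ and $u=|u^*|u'$. Then $\alpha^{-1}\beta=\Ad v'\,\Ad u'$. The converse is part of Theorem \ref{complete}.
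\end{proof}

For general $X$, the object $e_s(\alpha)$ cannot be replaced by its dimension. Refinements of the index of this kind are familiar for group symmetries, see \cite{z}.

\begin{example}
Let $\C$ be the category of complex representations of $\Z/2$, with sign representation $g$, and let $X=3\cdot\one\oplus g$. The objects $a=9\cdot\one\oplus7g$ and $b=12\cdot\one\oplus4g$ satisfy $a\ot b\cong X^4$. They define an automorphism of width $2$, with trivial context and $d(a)=d(X^2)$. Autoequivalences of the trivial context multiply $a$ by an invertible object. At the nontrivial group element, the characters of $X$, $a$ and $X^2$ take the values $2$, $2$ and $4$. So this automorphism is not a circuit.
\end{example}

\section{Quasi-Hopf chains and the quantum double}\label{s8}

Let $H$ and $K$ be finite dimensional quasi-Hopf algebras. Take $\C=H\md$, $X=H$, $\D=K\md$ and $Y=K$. Recall that $Z(\C)\simeq D(H)\md$, see \cite{hn2} and \cite[\S10]{bpv}. Let $n=\dim H$, and let $U_n$ be the subgroup of $\mathbb Q_{>0}^\times$ generated by the primes dividing $n$.

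\begin{lemma}\label{regular}
Let $\M$ be a context between $\C$ and $\D$.

{\rm(i)} $\dim K=n$. For $z\in\M_{01}$ we have $X\ot z\cong z\ot Y$, and the isomorphism class of this object depends only on $d(z)$.

{\rm(ii)} The numbers $d(z)$, $z\in\M_{01}$, generate a cyclic group $\delta\Z$, where $\delta=\delta(\M)>0$. The number $\delta^2$ is an integer dividing $n$.

{\rm(iii)} For each positive $t\in\delta\Z$ there is $R_t\in\M_{01}$ with $d(R_t)=tn$, such that for all $w\in\M_{10}$
\[
R_t\ot w\cong X^{\oplus td(w)},\qquad w\ot R_t\cong Y^{\oplus td(w)}.
\]
\end{lemma}

\begin{proof}
Let $S$ run over the simple objects of $\M_{01}$, with projective covers $P_S$. For $V\in\C$ we have $\dim\Hom(X,V)=\dim V=d(V)$. Therefore
\[
\dim\Hom(X\ot z,S)=\dim\Hom(X,S\ot z^*)=d(z)d(S).
\]
In the same way $\dim\Hom(z\ot Y,S)=d(z)d(S)$. So
\[
X\ot z\cong\bigoplus_SP_S^{\oplus d(z)d(S)}\cong z\ot Y.
\]
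Taking dimensions gives $n=\sum_Sd(S)d(P_S)=\dim K$, which proves (i).

All the products $d(z)d(S)$ are integers. Hence the $d(S)$ are commensurable, and they generate a cyclic group $\delta\Z$ with $\delta^2\in\Z$. The formula for $n$ shows that $\delta^2$ divides $n$. This proves (ii).

For (iii), put $R_t=\bigoplus_SP_S^{\oplus td(S)}$. Write $t=\sum_zm_zd(z)$ with integers $m_z$. In the Grothendieck group of projectives,
\[
[R_t]=\sum_z m_z[X\ot z]=\sum_z m_z[z\ot Y].
\]
It remains to note that $X\ot V\cong X^{\oplus d(V)}$ for $V\in\C$, and $V\ot Y\cong Y^{\oplus d(V)}$ for $V\in\D$.
\end{proof}

Define the \emph{index} of an isomorphism $\alpha:\A(H)\to\A(K)$ by
\[
\ind\alpha=d(e_s(\alpha))/n^s.
\]
It does not depend on $s$.

\begin{theorem}\label{main}
Let $H$ and $K$ be finite dimensional quasi-Hopf algebras, and $n=\dim H$.
\begin{itemize}
\item[(i)] The chains $\A(H)$ and $\A(K)$ are isomorphic if and only if $D(H)\md$ and $D(K)\md$ are braided equivalent.
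\item[(ii)] Two isomorphisms $\A(H)\to\A(K)$ differ by a circuit if and only if they have equivalent contexts and equal indices. A context $\M$ and a number $\nu$ occur together if and only if $\nu\in\delta(\M)U_n$.
\item[(iii)] There is a central extension
\[
1\to U_n\to\Aut\A(H)/\Circ\A(H)\to\Aut^{\rm br}(D(H)\md)\to1.
\]
\end{itemize}
\end{theorem}

\begin{proof}
Equivalences of contexts preserve $d$. So the first statement of (ii) follows from Theorem \ref{complete} and Lemma \ref{regular}(i).

In a factorization of width $s$ we have $d(a_0)d(b_0)=n^{2s}$, and both factors lie in $\delta\Z$. So $d(a_0)/\delta$ is an integer dividing $n^{2s}$, and the index belongs to $\delta U_n$.

Conversely, let $\M$ be any context and let $\nu\in\delta U_n$. Since $\delta^2\in U_n$, for large $s$ both $t=\nu n^{s-1}$ and $t'=\nu^{-1}n^{s-1}$ belong to $\delta\Z$. Put $a=R_t$ and $b=R_{t'}^*$. Then $td(b)=n^{2s-1}$, and Lemma \ref{regular}(iii) gives
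\[
a\ot b\cong X^{\oplus n^{2s-1}}\cong X^{2s},\qquad b\ot a\cong Y^{\oplus n^{2s-1}}\cong Y^{2s}.
\]
By Theorem \ref{structure}(ii), the corresponding generalized translation has context $\M$ and index $d(a)/n^s=\nu$. This completes (ii).

It follows that the chains are isomorphic exactly when there is a context between $\C$ and $\D$, that is, when $Z(\C)$ and $Z(\D)$ are braided equivalent. This is (i).

For (iii), let $\alpha:A\to B$ and $\beta:B\to E$ be isomorphisms between copies of $\A(H)$, and use them to identify the three algebras. Apply Proposition \ref{context} and (M2) to $L_0^A$, $L_0^B$ and $L_0^E$. This shows that $\M(\beta\alpha)$ is the product of $\M(\alpha)$ and $\M(\beta)$. For large $s$ and $s'$ we have
\begin{align*}
[L_0^A,L^E_{s+s'}]&\cong[L_0^A,L_s^B]\ot[L_s^B,L^E_{s+s'}],\\
X^s\ot[L_s^B,L^E_{s+s'}]&\cong[L_0^B,L^E_{s+s'}]\cong[L_0^B,L^E_{s'}]\ot X^s.
\end{align*}
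Taking dimensions yields $\ind(\beta\alpha)=\ind\alpha\cdot\ind\beta$. Thus $\alpha\mapsto(\M(\alpha)^{-1},\ind\alpha)$ is a homomorphism to $\BrPic(\C)\times\mathbb R_{>0}^\times$. By (ii), its kernel is $\Circ\A(H)$ and its image projects onto $\BrPic(\C)$. Since $\delta=1$ for the trivial context, the kernel of this projection is $\{1\}\times U_n$, which is central. Finally, $\BrPic(\C)\cong\Aut^{\rm br}(D(H)\md)$.
\end{proof}

\begin{examples}
Let $k=\mathbb C$.

1) For the group algebra of $\Z/2$, the Brauer--Picard group has order two, and its nontrivial element has $\delta=\sqrt2$. The index identifies $\Aut/\Circ$ with the infinite cyclic group generated by $\sqrt2$. This recovers the known result that the Kramers--Wannier duality generates the group, see \cite{mlc}.

2) For Sweedler's four dimensional Hopf algebra, the Brauer--Picard group is $PSL_2(\mathbb C)\times\Z/2$ by \cite{bn}. So $\Aut/\Circ$ is a central extension of this group by $\Z$. In particular, this chain has uncountably many automorphisms which are pairwise inequivalent modulo circuits. By Theorem \ref{complete} and the finiteness of Brauer--Picard groups, this cannot happen for the chain of a complex fusion category.
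\end{examples}

\end{document}
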